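\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\mmse}{\operatorname{mmse}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sC}{\mathsf{C}}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}

\begin{document}

\title{When Local Information Suffices in General Labeled Block Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the labeled stochastic block model, one observes a sparse random graph with
hidden clusters together with a little information about the node labels. For
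two symmetric clusters, Kanade, Mossel and Schramm conjectured, and Yu and
Polyanskiy proved, that a local algorithm classifies the nodes as well as any
algorithm that sees the whole graph.

We study this question for general block models, with any number of clusters of
any sizes, assuming that the edge probabilities are within a bounded factor of
one another. Suppose that the connectivity matrix has rank $r$. We show that
local belief propagation is Bayes optimal once every nonzero eigenvalue satisfies
the Kesten--Stigum condition with a factor $C\sqrt r$ to spare. We also show that
the order $\sqrt r$ is sharp: there are models a factor $c\sqrt r$ above the
Kesten--Stigum bound in which the whole graph is strictly more informative than
any bounded neighborhood. When the matrix is invertible a constant factor
suffices, and if in addition all clusters are small, belief propagation is
optimal all the way down to the Kesten--Stigum bound.
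\end{abstract}

\section{Introduction}

In the stochastic block model, each of $n$ nodes belongs to one of $k$ hidden
clusters, and two nodes are joined with a probability that depends on their
clusters. When the degrees are of constant order, a constant fraction of the
nodes is bound to be misclassified. One then asks how much can be learned about
the label of a typical node, and by what kind of algorithm.

Decelle, Krzakala, Moore and Zdeborov\'a~\cite{DKMZ} proposed belief propagation
as the answer. If the degree is $d$ and $\lambda$ is an eigenvalue of the
normalized connectivity matrix, then belief propagation amplifies a weak signal
along the corresponding eigenvector when $d\lambda^2>1$. This is the
Kesten--Stigum condition. It says that the algorithm learns something, but not
that it learns everything that can be learned. Indeed, Ricci-Tersenghi,
Semerjian and Zdeborov\'a~\cite{RSZ} predicted that some inference problems have
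\emph{hybrid-hard} phases, in which belief propagation achieves non-trivial but
suboptimal accuracy.

\subsection{The labeled stochastic block model}

Kanade, Mossel and Schramm~\cite{KMS} considered the model in which a small
random fraction of the labels is revealed. The revealed labels break the symmetry
between clusters, so a \emph{local} algorithm, which classifies a node by looking
at its neighborhood, has a chance to succeed. They conjectured that for two
symmetric clusters such an algorithm is always optimal. After progress
in~\cite{MNS16,MX,ACGP}, this was proved by Yu and Polyanskiy~\cite{YP}.

For $k$ symmetric clusters, Gu and Polyanskiy~\cite{GP} proved optimality when
$d\lambda^2>1+C\max\{\lambda,1/k\}\log k$, and showed that it can fail when
$d\lambda^2<1$; see also~\cite{CS20,Lee}. Much less is known without symmetry.
The closest result is due to Chin and Sly~\cite{CS21}, who work in the unlabeled
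model. They prove optimality of a variant of belief propagation at large
signal-to-noise ratio, assuming among other things equal degrees, transition
probabilities bounded below, and well separated clusters. Their threshold depends
on the number of clusters, on their sizes and on the separation.

\subsection{How long does global information help?}

A separation assumption guarantees that most nodes can be classified exactly.
Many natural models are not like this. If the label of a node is a point in a
low-dimensional latent space, there may be a huge number of clusters, many of
them almost identical. However large the degree, some of them are on the verge of
becoming distinguishable. It is then not clear that any threshold in terms of the
spectrum should exist.

\begin{question}
How far above the Kesten--Stigum bound can global information remain useful? Is
there an answer that does not depend on the number, sizes or separation of the
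clusters?
\end{question}

\begin{question}
Are there general classes of asymmetric models in which the Kesten--Stigum
condition itself makes local algorithms optimal?
\end{question}

\subsection{Our results}

Let $r$ be the rank of the connectivity matrix, let $\lambda$ be the smallest
absolute value of a nonzero eigenvalue, and let $B$ be the ratio between the
largest and smallest edge probabilities. Our first two results answer Question~1
up to a constant factor.

\begin{theorem}[Informal version]
If $d\lambda^2\ge C(B)\sqrt r$, then given any positive fraction of revealed
labels, a local algorithm computes the posterior distribution of a typical label
given the entire graph.
\end{theorem}

\begin{theorem}[Informal version]
There are models with $B\le2$, arbitrarily large rank $r$, one percent of the
labels revealed, and $d\lambda^2\ge c\sqrt r$, in which every local algorithm has
at least twice the logarithmic loss of the optimal global algorithm.
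\end{theorem}

Thus no constant multiple of the Kesten--Stigum bound works for all block
models, and the correct multiple grows like the square root of the rank. The
models in Theorem~2 have far more clusters than their rank. At the other extreme,
the dependence on $r$ disappears, and we obtain a positive answer to Question~2.

\begin{theorem}[Informal version]
If the connectivity matrix is invertible, then a local algorithm is optimal when
$d\lambda^2\ge CB\log(2B)$. If moreover no cluster contains more than a $c/B^2$
fraction of the nodes, then it is optimal whenever $d\lambda^2\ge1$.
\end{theorem}

The constant $1$ cannot be lowered, already for symmetric
models~\cite{Sly,MSS,GP}. Theorems~1 and~3 allow unequal degrees and eigenvalues
of either sign. They also hold for the noisy labels proposed in~\cite{KMS}.

As in~\cite{MNS16}, we first show that local information gives a rough estimate,
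and then show that the influence of distant labels contracts. As
in~\cite{ACGP,GP}, we measure this influence by the increment of a convex
function. The main new ingredient is Proposition~\ref{prop:key}, which bounds the
contraction factor by $O(\sqrt r/(d\lambda^2))$ even when no label can be
identified exactly.

\subsection*{Open Problems}

Our results do not settle the symmetric model with a small number $k\ge3$ of
clusters just above the Kesten--Stigum bound. We also do not know whether the
dependence on $B$ can be removed from Theorem~1; our proof does not allow zero
edge probabilities. Finally, it would be interesting to extend Theorem~1 to
matrices that have, besides $r$ large eigenvalues, further eigenvalues far below
the Kesten--Stigum bound.

\setcounter{theorem}{0}

\section{Model}

\subsection{Stochastic Block Model}

Let $\pi$ be a probability distribution on $[k]$ with full support, and let $K$
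be a symmetric $k\times k$ matrix with positive entries. Functions on $[k]$ carry
the inner product $(h,h')=\sum_x\pi(x)h(x)h'(x)$ and its norm $\|h\|$. We write
$\pi(h)=(h,1)$, and let $K$ act as the self-adjoint operator
\[
(Kh)(x)=\sum_yK(x,y)h(y)\pi(y),\qquad\text{normalized so that }\max_x(K1)(x)=1 .
\]
The labels $\sigma_v$, $v\in[n]$, are independent with law $\pi$. Given the
labels, each pair $u,v$ is an edge of $G$ independently with probability
$dK(\sigma_u,\sigma_v)/n$. Thus $d$ is the largest expected degree. All
parameters are fixed as $n\to\infty$.

Let $V$ be the range of $K$, let $r=\dim V$, and let $\lambda$ be the smallest
absolute value of a nonzero eigenvalue of $K$. Put
\[
\theta=d\lambda^2,\qquad B=\max K/\min K,\qquad \pi_*=\max_x\pi(x).
\]
By the normalization, all entries of $K$ lie in $[1/B,B]$.

\noindent{\bf Labeled Block Model}: Each node independently emits an observation
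$\omega_v\sim Q(\cdot\mid\sigma_v)$ from a finite alphabet. We call $Q$
\emph{informative} if the $k$ distributions $Q(\cdot\mid x)$ are linearly
independent. One example is revealing each label with probability $p>0$. Another
is reporting the true label with probability $p>0$ and a uniform label otherwise.

\noindent{\bf Cluster Recovery}: Let $G_t(v)$ be the ball of radius $t$ around
$v$, and let $\mathrm{BP}_t(v)$ be the output of the following local algorithm.

\begin{center}\fbox{\begin{minipage}{0.88\textwidth}
\begin{algorithm}[Belief propagation]\mbox{}

If $G_t(v)$ is not a tree, output $\pi$. Otherwise root it at $v$ and proceed
from the leaves to the root, normalizing so that $\pi(\ell_u)=1$.
\begin{enumerate}
\item For $u$ at depth $t$, set $\ell_u(x)\propto Q(\omega_u\mid x)$.
\item For every other $u$, set
$\ell_u(x)\propto Q(\omega_u\mid x)\,e^{-d(K1)(x)}\prod_{u'\text{ child of }u}(K\ell_{u'})(x)$.
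\item Output the distribution $\pi(x)\ell_v(x)$.
\end{enumerate}
\end{algorithm}
\end{minipage}}\end{center}

We say that \emph{local information suffices} if
\[
\lim_{t\to\infty}\limsup_{n\to\infty}\
\E\,\big\|\Pr[\sigma_v\in\cdot\mid G,\omega]-\mathrm{BP}_t(v)\big\|_{\mathrm{TV}}=0 .
\]
In that case Algorithm~1 attains, in the limit, the Bayes risk for every bounded
loss on a node label. In particular it attains the optimal fraction of correctly
classified nodes.

\subsection{Information Flow on Trees}

Let $T$ be the Galton--Watson tree whose root $\rho$ has a label of law $\pi$,
and in which a node with label $x$ has $\mathrm{Poisson}(dK(x,y)\pi(y))$ children
with label $y$. Its nodes emit observations through $Q$. Let $T_t$ be the tree up
to depth $t$. For fixed $t$, the ball $G_t(v)$ with its labels and observations
converges in distribution to $T_t$~\cite{BJR}.

Let $\ell_t^-$ be the density, with respect to $\pi$, of the posterior of
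$\sigma_\rho$ given $T_t$ and its observations. Let $\ell_t^+$ be the density when
the labels at depth $t$ are given as well. Write $\mu_t^\pm$ for their laws. Note
that $\E[\ell_t^+\mid\ell_t^-]=\ell_t^-$. The \emph{boundary is irrelevant} if
$\E\|\ell_t^+-\ell_t^-\|^2\to0$.

\noindent{\bf Messages}: A \emph{message} is a function $z\ge0$ on $[k]$ with
$\pi(z)=1$. A \emph{message law} is a distribution $\nu$ on messages with mean the
constant function $1$. We write $f_z=Kz$. All these functions take values in
$[\min K,\max K]$, and $\pi(f_z)\le1$.

If a child's message has law $\nu$, then its law given the label $y$ is
$z(y)\nu(dz)$. So given that a node has label $x$, the messages $z_1,z_2,\dots$ of
its children form a Poisson process with intensity $d\,f_z(x)\nu(dz)$. We denote
by $X$ the label of the node, and by $Y$ this process together with the node's own
observation $\omega$. The likelihood of $Y$ is proportional to
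\begin{equation}\label{eq:L}
L(x)=Q(\omega\mid x)\,e^{-d(K1)(x)}\prod_jf_{z_j}(x).
\end{equation}

We use standard facts about a Poisson process with finite intensity
$\eta$~\cite[Chapters 4 and 12]{LP}. For bounded $c$ and bounded symmetric $P$,
the compensated sums
\[
\mathcal I_1(c)=\sum_jc(z_j)-\int c\,d\eta,\qquad
\mathcal I_2(P)=\sum_{j\ne j'}P(z_j,z_{j'})-2\sum_j\int P(z_j,\cdot)\,d\eta+\iint P\,d\eta\,d\eta
\]
are centered and uncorrelated. The $j$th cumulant of $\mathcal I_1(c)$ is
$\int c^jd\eta$ for $j\ge2$, and $\E\,\mathcal I_2(P)^2=2\iint P^2d\eta\,d\eta$.
For bounded $F$, the Mecke formula gives
\begin{equation}\label{eq:mecke}
\E[F(Y)\mathcal I_2(P)]=\iint P(z,z')\,
\E\big[F(Y{+}z{+}z')-F(Y{+}z)-F(Y{+}z')+F(Y)\big]\,\eta(dz)\eta(dz'),
\end{equation}
where $Y+z$ is $Y$ with the point $z$ added.

\section{Optimal recovery in the low rank regime}

\begin{theorem}\label{thm:rank}
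For every $B$ there is a constant $C(B)$ with the following property. For every
$k$, $\pi$ and $K$ with entry ratio at most $B$ and rank $r$, and every
informative $Q$, if $d\lambda^2\ge C(B)\sqrt r$, then the boundary is irrelevant
and local information suffices.
\end{theorem}

The idea is easiest to see in a Gaussian analogue, which we use only as
motivation. Suppose that the children provide the observation
$Y=\sqrt\theta\,\xi+Z$ of a label $\xi\in\mathbb R^r$, where $Z$ is standard
Gaussian. Let $u$ be a unit linear function of $\xi$, let $\hat u(Y)$ be its
posterior mean, and let $e=u-\hat u$. The effect of one child on its parent is
governed by $\E|\nabla\hat u|^2=\theta\,\E|\Cov(\xi,u\mid Y)|^2$. Cauchy--Schwarz
bounds this by $O(r/\theta)$. However, integrating by parts twice gives
\[
2\,\E|\nabla\hat u|^2=\E\big[e^2(|Z|^2-r)\big],
\]
and the right side is $O(\sqrt r/\theta)$. We prove a version of this for the
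Poisson process of messages, with an error term that is uniform over all models.

The first lemma is standard (see~\cite{MNS15,KMS,MX}); a proof is in
Appendix~\ref{app:tree}.

\begin{lemma}\label{lem:tree}
If the boundary is irrelevant, then local information suffices.
\end{lemma}

Let $\nu$ be a message law, let $g=f_z$ for some message $z$, and let $w\in V$.
Draw $X$ from the distribution proportional to $\pi(x)g(x)$, draw $Y$ given $X$ as
above, and define
\[
u=w/g,\qquad h_Y(y)=\Cov\big(K(y,X),u(X)\mid Y\big),\qquad
\Gamma(\nu,g,w)=d\,\E\|h_Y\|^2 .
\]

\begin{lemma}\label{lem:step}
Let $\gamma<1/B$. Suppose that for all large $t$, all mixtures $\nu$ of $\mu_t^-$
and $\mu_t^+$, and all $g,w$ as above, $\Gamma(\nu,g,w)\le\gamma\|w\|^2$. Then the
boundary is irrelevant.
\end{lemma}

\begin{proof}
For a linear operator $A$, put $\Phi(L)=\|AL\|^2/\pi(L)$. With $L$ as
in~\eqref{eq:L}, let
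\[
\Psi(\nu)=\sum_\omega\sum_{j\ge0}\frac{d^j}{j!}\int\Phi(L)\,\nu(dz_1)\cdots\nu(dz_j).
\]
Then $\E\|A\ell_{t+1}^\pm\|^2=\Psi(\mu_t^\pm)$, so by orthogonality
$\E\|A(\ell_{t+1}^+-\ell_{t+1}^-)\|^2=\Psi(\mu_t^+)-\Psi(\mu_t^-)$. Set
$\nu_s=(1-s)\mu_t^-+s\mu_t^+$, $f=K\ell_t^+$, $g=K\ell_t^-$ and $w=f-g$.
Differentiating the series term by term,
\begin{equation}\label{eq:deriv}
\frac{\partial}{\partial s}\Psi(\nu_s)=d\sum_\omega\sum_{j\ge0}\frac{d^j}{j!}
\int\E_{f,g}\big[\Phi(Lf)-\Phi(Lg)\big]\,\nu_s(dz_1)\cdots\nu_s(dz_j).
\end{equation}
Since $\E[w\mid g]=0$, we may subtract the linear term of $\Phi$ at $Lg$. What
remains is exactly
\[
\pi(Lf)\,\Big\|\frac{A(Lf)}{\pi(Lf)}-\frac{A(Lg)}{\pi(Lg)}\Big\|^2 .
\]
Take $A=K$. As $f=g(1+u)$, this equals $\pi(Lg)\|h_Y\|^2/\E[1+u(X)\mid Y]$, which
is at most $B\,\pi(Lg)\|h_Y\|^2$. Weighted by $\pi(Lg)$, the measure
in~\eqref{eq:deriv} is $\pi(g)\le1$ times the law of $Y$. Hence
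$\delta_t=\E\|K(\ell_t^+-\ell_t^-)\|^2$ satisfies
$\delta_{t+1}\le B\gamma\,\delta_t$ for large $t$, and $\delta_t\to0$.

Now take $A=\Id$. The same computation, with the trivial bound on the covariance,
gives $\E\|\ell_{t+1}^+-\ell_{t+1}^-\|^2\le C\delta_t$ for a constant $C$ that
depends on the model but not on $t$.
\end{proof}

Call $\nu$ \emph{$m$-informative} if $\int(h,z)^2\nu(dz)\ge m\|h\|^2$ for all
$h\in V$. Let $m_t$ be the largest $m$ for which $\mu_t^-$ is $m$-informative.
Then $m_0>0$ because $Q$ is informative. By Jensen's inequality, $m_t$ is
nondecreasing, and every mixture of $\mu_t^-$ and $\mu_t^+$ is $m_t$-informative.

Suppose that $\nu$ is $m$-informative with $m>0$. Define
$\mathsf F:L^2(\nu)\to V$ by $\mathsf Fc=\int c(z)f_z\,\nu(dz)$. Its adjoint is
$(\mathsf F^*h)(z)=(Kh,z)$, so $\mathsf F\mathsf F^*\succeq m\lambda^2\,\Id$ on
$V$. For $h\in V$ set
\[
c_h=\mathsf F^*(\mathsf F\mathsf F^*)^{-1}h,\qquad W_h=\frac1d\sum_jc_h(z_j).
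\]
Then $\mathsf Fc_h=h$ and $\|c_h\|_\nu^2\le\|h\|^2/(m\lambda^2)$, where
$\|\cdot\|_\nu$ is the norm of $L^2(\nu)$.

\begin{lemma}\label{lem:linear}
We have $\E[W_h\mid X=x]=h(x)$, and
\[
\Var(W_h\mid X=x)\le\frac{B\|h\|^2}{\theta m},\qquad
\sum_x\pi(x)\Var(W_h\mid X=x)\le\frac{\|h\|^2}{\theta m}.
\]
If, for $\nu=\mu_t^-$, every $h\in V$ has an unbiased estimator whose
$\pi$-averaged variance is at most $a\|h\|^2$, then $1/m_{t+1}\le1+a$. In
particular $\lim_tm_t\ge1-1/\theta$.
\end{lemma}

\begin{proof}
The conditional mean is $(\mathsf Fc_h)(x)$ and the conditional variance is
$d^{-1}\int c_h^2f_z(x)\,\nu(dz)$. The variance bounds follow from $f_z\le B$ and
$\pi(f_z)\le1$. If $W$ is an estimator as in the statement and $X\sim\pi$, then
\[
\E\big(\E[h(X)\mid Y]\big)^2\ge\frac{(\E\,h(X)W)^2}{\E W^2}\ge\frac{\|h\|^2}{1+a}.
\]
Taking $W=W_h$ gives $m_{t+1}\ge\theta m_t/(1+\theta m_t)$, and we let
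$t\to\infty$.
\end{proof}

For the next two statements, assume that $\nu$ is $\frac12$-informative, that
$\theta\ge\sqrt r$, and that $\|w\|=1$. The notation $\lesssim$ hides constants
that depend only on $B$ and on the order of the moment under consideration. We
write $\av{\cdot}$ for the average over independent samples $X,X',X'',\dots$ from
the posterior given $Y$. Each of these has the same joint law with $Y$ as the true
label. Put
\[
e(x)=u(x)-\av u,\qquad \mathcal V=\av{e^2},\qquad \Omega(x)=1+|w(x)|,\qquad
\epsilon_h(x)=h(x)-W_h .
\]
The law of $X$ is at most $B\pi$, so $\E\,\Omega(X)^2\lesssim1$. Call a function
$Z(x)=Z(x,Y)\ge0$ \emph{tame} if $\E[Z(X)^j\mid X]\lesssim1$ for every $j$. Sums
and products of tame functions are tame.

Let $P(z,z')=(f_z,(\mathsf F\mathsf F^*)^{-1}f_{z'})$. This is the kernel of the
orthogonal projection of $L^2(\nu)$ onto the space of functions $z\mapsto(h,z)$,
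$h\in V$. Therefore
\begin{equation}\label{eq:P}
\int P(z,z)\,\nu(dz)=\iint P^2\,d\nu\,d\nu=r,\qquad
P(z,z)=\|c_{f_z}\|_\nu^2\le2B^2/\lambda^2 .
\end{equation}

\begin{lemma}\label{lem:moments}
\begin{enumerate}
\item[(a)] For $j=2,3$, the function
$\zeta_j(x)=\dfrac{d\,\theta^{j-1}}r\displaystyle\int\epsilon_{f_z}(x)^{2j}\,\nu(dz)$
is tame.
\item[(b)] $\E[e(X)^4/\Omega(X)^2]\lesssim\theta^{-2}$, and
$\E[\mathcal V\av Z]\lesssim\theta^{-1}$ for every tame $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $c_h$ lies in the range of $P$, we have
$|c_h(z)|\le\|c_h\|_\nu\sqrt{P(z,z)}\lesssim\|c_h\|_\nu\sqrt d$, using
$\theta\ge1$. Given $X$, the $j$th cumulant of
$\epsilon_h(X)=-\mathcal I_1(c_h)/d$ is thus $O((\|c_h\|_\nu^2/d)^{j/2})$.
Consequently
\begin{equation}\label{eq:mom}
\E\big[|\epsilon_h(X)|^j\mid X\big]\lesssim(\|c_h\|_\nu^2/d)^{j/2}.
\end{equation}
Part (a) follows from~\eqref{eq:mom} and Minkowski's inequality, since
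$\int(P(z,z)/d)^j\nu(dz)\lesssim\theta^{1-j}r/d$ by~\eqref{eq:P}.

By~\eqref{eq:mom}, $Z_0=\sqrt\theta\,(|\epsilon_w|+|\epsilon_g|)$ is also tame.
For any tame $Z$ we claim that
\begin{equation}\label{eq:weight}
\E[\Omega(X)^2Z(X)]\lesssim1,\qquad\E[\Omega(X)^2Z(X')]\lesssim1 .
\end{equation}
The first bound follows by conditioning on $X$. The second follows from the first
and Cauchy--Schwarz, because
$\Omega(X)\le\Omega(X')+|\epsilon_w(X)|+|\epsilon_w(X')|$. Next,
\[
|u(x)-u(x')|\lesssim|w(x)-w(x')|+|w(x)|\,|g(x)-g(x')|
\lesssim\theta^{-1/2}\,\Omega(x)\big(Z_0(x)+Z_0(x')\big).
\]
By Jensen's inequality,
\begin{align*}
\E[e(X)^4/\Omega(X)^2]&\lesssim\theta^{-2}\,\E\big[\Omega(X)^2(Z_0(X)^4+Z_0(X')^4)\big],\\
\E[\mathcal V\av Z]&\lesssim\theta^{-1}\,\E\big[\Omega(X)^2(Z_0(X)^4+Z_0(X')^4+Z(X'')^2)\big].
\end{align*}
Now apply~\eqref{eq:weight}.
\end{proof}

\begin{proposition}\label{prop:key}
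Under these assumptions, $\Gamma(\nu,g,w)\lesssim\sqrt r/\theta$.
\end{proposition}

\begin{proof}
Let $J=\mathcal I_2(P)$, compensated with respect to the intensity
$d\,f_z(X)\nu(dz)$. By~\eqref{eq:P}, $\E[J^2\mid X]\le2B^2d^2r$. So
Lemma~\ref{lem:moments} gives
\begin{equation}\label{eq:upper}
\big|\E[e(X)^2J]\big|\le\E\big[e(X)^4/\Omega(X)^2\big]^{1/2}\,
\E\big[\Omega(X)^2J^2\big]^{1/2}\lesssim d\sqrt r/\theta .
\end{equation}

We now compute the same expectation exactly. Put $\phi_z=f_z/\av{f_z}-1$, so that
$\av{\phi_z}=0$ and $|\phi_z|\le B$. For two messages $z,z'$ define
\[
D=\av{e\phi_z},\qquad D'=\av{e\phi_{z'}},\qquad S=\av{\phi_z\phi_{z'}},\qquad
\Lambda=\av{e\phi_z\phi_{z'}}-S(D+D').
\]
Note that $1+S\ge1/B$. Adding the point $z$ to $Y$ multiplies the posterior by
$1+\phi_z$, and so shifts the posterior mean of $u$ by $D$. Adding both points
shifts it by
\[
\Delta=\frac{\av{e(1+\phi_z)(1+\phi_{z'})}}{1+S}=D+D'+\frac\Lambda{1+S}.
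\]
The second difference of $e^2$ in~\eqref{eq:mecke} is therefore
\[
(e-\Delta)^2-(e-D)^2-(e-D')^2+e^2=-2e(\Delta-D-D')+\Delta^2-D^2-D'^2 .
\]
Multiplying by $(1+\phi_z)(1+\phi_{z'})$ and averaging over the posterior gives
\[
(1+S)\big[2DD'-(\Delta-D-D')^2\big]=2DD'+\mathcal R_1+\mathcal R_2,\qquad
\mathcal R_1=2SDD'-\Lambda^2,\quad\mathcal R_2=\frac{S\Lambda^2}{1+S}.
\]
Write $[\![H]\!]=\iint P(z,z')\av{f_z}\av{f_{z'}}H(z,z')\,\nu(dz)\nu(dz')$.
Applying~\eqref{eq:mecke} given $X$, and then conditioning on $Y$, we obtain
\begin{equation}\label{eq:identity}
\E[e(X)^2J]=d^2\,\E\big(2[\![DD']\!]+[\![\mathcal R_1]\!]+[\![\mathcal R_2]\!]\big).
\end{equation}

\emph{The main term.} We have $\av{f_z}D=\Cov(f_z(X),u(X)\mid Y)=(h_Y,z)$, and
$h_Y\in V$. This function of $z$ is fixed by the projection $P$. Since $\nu$ is
$\frac12$-informative,
\begin{equation}\label{eq:main}
2[\![DD']\!]=2\int(h_Y,z)^2\,\nu(dz)\ge\|h_Y\|^2 .
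\end{equation}

\emph{The first remainder.} Expand $\mathcal R_1$, and write each product of
posterior averages as a single average over independent samples $X^1,\dots,X^4$.
This gives a bounded number of terms of the form
$\av{e(X^1)e(X^2)\,a(z)\,a'(z')}$. In each term, $a(z)$ is a product of between
two and four factors $\phi_z(X^i)$, and likewise $a'(z')$. Put
$\Xi(x)=\int\phi_z(x)^4\nu(dz)$. Since $|\phi_z|\le B$, both $\|a\|_\nu^2$ and
$\|a'\|_\nu^2$ are $\lesssim\sum_i\Xi(X^i)$. As $P$ has operator norm $1$,
\[
\big|[\![\mathcal R_1]\!]\big|\lesssim\Big\langle|e(X^1)e(X^2)|\sum_i\Xi(X^i)\Big\rangle
\lesssim\mathcal V\av{\Xi^2}^{1/2}.
\]
Moreover $\phi_z=(\epsilon_{f_z}-\av{\epsilon_{f_z}})/\av{f_z}$, so
$\Xi\lesssim\frac r{d\theta}(\zeta_2+\av{\zeta_2})$. By Lemma~\ref{lem:moments},
\begin{equation}\label{eq:R1}
\E\big|[\![\mathcal R_1]\!]\big|\lesssim\frac r{d\theta}\,\E\big[\mathcal V\av{1+\zeta_2^2}\big]
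\lesssim\frac r{d\theta^2}.
\end{equation}

\emph{The second remainder.} Put $s_z=\av{\phi_z^4}^{1/4}$. Then
$|S|\le s_zs_{z'}$ and $|\Lambda|\lesssim\sqrt{\mathcal V}\,s_zs_{z'}$, so
$|\mathcal R_2|\lesssim\mathcal V s_z^3s_{z'}^3$. By Cauchy--Schwarz
and~\eqref{eq:P},
\begin{equation}\label{eq:R2}
\E\big|[\![\mathcal R_2]\!]\big|\lesssim\sqrt r\;\E\Big[\mathcal V\int\av{\phi_z^6}\,\nu(dz)\Big]
\lesssim\frac{r^{3/2}}{d\theta^2}\,\E[\mathcal V\av{\zeta_3}]\lesssim\frac{r^{3/2}}{d\theta^3}.
\end{equation}

Combining~\eqref{eq:upper}--\eqref{eq:R2} and dividing by $d$,
\[
\Gamma=d\,\E\|h_Y\|^2\lesssim\frac{\sqrt r}\theta+\Big(\frac{\sqrt r}\theta\Big)^2
+\Big(\frac{\sqrt r}\theta\Big)^3\lesssim\frac{\sqrt r}\theta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Take $C(B)\ge3$. By Lemma~\ref{lem:linear}, $m_t\ge\frac12$ for large $t$. Since
$\Gamma$ is quadratic in $w$, Proposition~\ref{prop:key} gives the hypothesis of
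Lemma~\ref{lem:step} with $\gamma\lesssim\sqrt r/\theta$. This is less than $1/B$
when $C(B)$ is large enough. Lemma~\ref{lem:tree} transfers the conclusion to the
graph.
\end{proof}

\section{Limits of local algorithms above the Kesten--Stigum bound}

We now show that the factor $\sqrt r$ is needed. Below, $H$ is entropy in nats, so
a conditional entropy of $\sigma_v$ is the smallest possible logarithmic loss.

\begin{theorem}\label{thm:lower}
Let each label be revealed with probability $p\in(0,\frac1{100}]$. For all large
$j$ there is a block model of rank $r=2^j+1$, with equal cluster sizes, equal
degrees, nonnegative eigenvalues, $B\le2$ and $d\lambda^2\ge\frac p{1000}\sqrt r$,
such that for every $t\ge1$,
\[
\limsup_{n\to\infty}H(\sigma_v\mid G,\omega)\le\frac{7\sqrt{r-1}}p,\qquad
\lim_{n\to\infty}H\big(\sigma_v\mid G_t(v),\omega_{G_t(v)}\big)\ge\frac{18\sqrt{r-1}}p .
\]
\end{theorem}

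The labels will be the words of a good code for the Gaussian channel in dimension
$N=r-1$. It is known that the estimation error of such a code follows the Gaussian
curve $1/(1+s)$, until the signal-to-noise ratio $s$ reaches the value at which
the code can be decoded. There it drops to zero (see~\cite{MGS}, and~\cite{Dytso}
for the width of the drop). A local algorithm stalls at $s\approx\theta-1$, while
correctly labeled neighbors would provide $s\approx\theta$. The drop has relative
width about $1/\sqrt N$, so it fits between these two values as long as
$\theta\ll\sqrt N$.

Let $N=2^j$. Let $\mathbb G$ be the group generated by the $j$-fold tensor
products of the $2\times2$ identity,
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. It consists of $2N^2$
orthogonal matrices and contains $-\Id$. It spans all $N\times N$ matrices, so
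only scalars commute with it. Given $\xi_1,\dots,\xi_M\in\mathbb R^N$, take the
label set $\mathbb G\times[M]$ with the uniform distribution, and attach to the
label $(O,i)$ the vector $\xi(O,i)=O\xi_i$. Thus $k=2N^2M$, the random vector $\xi$
has mean zero, and its covariance is scalar.

For a standard Gaussian vector $Z$, define
\[
\sI(s)=I(\xi;\sqrt s\,\xi+Z),\qquad
\mmse(s)=\tfrac1N\E\big|\xi-\E[\xi\mid\sqrt s\,\xi+Z]\big|^2,\qquad
\sC(s)=\tfrac N2\log(1+s).
\]
The function $\mmse$ is nonincreasing, and $\sI'=\frac N2\mmse$~\cite{GSV05}. Set
$c=p/1000$.

\begin{lemma}\label{lem:code}
For large $N$ there are such vectors with $\E\,\xi\xi^{\mathsf T}=\Id$, and a
number $s_1\in[c\sqrt N,2c\sqrt N]$, such that
\[
\sC(s_1)-3\sqrt N\le\sI(s_1)\le\log k\le\sC(s_1)+3\sqrt N .
\]
\end{lemma}

\begin{proof}
We use Shannon's random coding argument. Let $s=\frac32c\sqrt N$ and
$M=\lceil e^{\sC(s)}\rceil$. Let $x_1,\dots,x_M$ be independent standard Gaussian
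vectors, and observe $\sqrt s\,x_i+Z$ for a uniform index $i$. The information
density $\iota$ of this channel with Gaussian input has mean $\sC(s)$ and variance
$Ns/(1+s)$. By Jensen's inequality over the other $M-1$ words, the expected
conditional entropy of $i$ is at most
\[
\E\log(1+Me^{-\iota})\le2+\E|\iota-\sC(s)|\le2+\sqrt N .
\]
The average power $\beta=\frac1{NM}\sum_i|x_i|^2$ has mean $1$ and variance
$2/(NM)$. So for large $N$, some choice of words has conditional entropy at most
$4+2\sqrt N$ and $|\beta-1|\le1/N$.

Put $\xi_i=x_i/\sqrt\beta$ and $s_1=\beta s$. Then the covariance is $\Id$ and
$|\sC(s_1)-\sC(s)|\le1$. By the chain rule, $\sI(s_1)$ is at least the information
about $i$ given $O$, which is at least $\log M-4-2\sqrt N$. Finally,
$\log k=\log M+\log(2N^2)$.
\end{proof}

Fix these vectors. The block model is
\[
K(x,y)=1+\lambda\,\xi(x)\cdot\xi(y),\qquad\theta=s_1+\tfrac34,\qquad d=\theta/\lambda^2,
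\]
where $\lambda>0$ will be chosen small. Here $K1=1$, and the nonzero eigenvalues
are $1$ and $\lambda$, the latter with multiplicity $N$. For large $N$ we have
$c\sqrt r\le\theta\le1+s_1\le3c\sqrt N$, and for small $\lambda$ we have $B\le2$.

\begin{proposition}\label{prop:local}
If $N$ is large and $\lambda$ is small enough, then
$H(\sigma_\rho\mid T_t,\omega_{T_t})\ge18\sqrt N/p$ for all $t\ge1$.
\end{proposition}

\begin{proof}
Linear estimation gives $\mmse(s)\le1/(1+s)$. By Lemma~\ref{lem:code}, the
integral over $[0,s_1]$ of the difference between the two sides is at most
$6/\sqrt N$. So with $s_0=s_1-\frac18$, and $N$ large,
\begin{equation}\label{eq:plateau}
\mmse(s_0)\ge8\int_{s_0}^{s_1}\mmse(s)\,ds\ge\frac1{1+s_1}-\frac{48}{\sqrt N}\ge\frac{0.98}\theta .
\end{equation}

For a message $z$, let $\bar\xi_z=\sum_x\pi(x)z(x)\xi(x)$, so that
$f_z(x)=1+\lambda\,\xi(x)\cdot\bar\xi_z$. The law $\mu_t^-$ is invariant under
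$\mathbb G$. Under it, $\bar\xi_z$ therefore has mean zero and covariance
$\alpha_t\Id$ for some $\alpha_t\in[0,1]$, with $\alpha_0=p$.

Given the root label $x$, the log-likelihood vector
$(\sum_j\log f_{z_j}(y))_{y\in[k]}$ is compound Poisson with rate
$\theta/\lambda^2$ and jumps of size $O(\lambda)$. Its mean and covariance are
\[
\theta\alpha_t\big(\xi(x)\cdot\xi(y)-\tfrac12|\xi(y)|^2\big)+O(\lambda)
\quad\text{and}\quad\theta\alpha_t\,\xi(y)\cdot\xi(y')+O(\lambda),
\]
with constants that depend on the code but not on $t$. By the central limit
theorem, as $\lambda\to0$ its law approaches that of the log-likelihood vector of
the Gaussian channel with $s=\theta\alpha_t$, uniformly in $t$. The posterior mean
and entropy are bounded continuous functions of this vector. Hence, uniformly
in~$t$,
\begin{align}
\alpha_{t+1}&=1-(1-p)\mmse(\theta\alpha_t)+o(1),\label{eq:SE}\\
H(\sigma_\rho\mid T_{t+1},\omega_{T_{t+1}})&=(1-p)\big(\log k-\sI(\theta\alpha_t)\big)+o(1).\label{eq:ent}
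\end{align}
If $\theta\alpha_t\le s_0$, then~\eqref{eq:plateau} and~\eqref{eq:SE} give
$\theta\alpha_{t+1}\le\theta-0.97+o(1)<s_0$. So $\theta\alpha_t\le s_0$ for all
$t$. By~\eqref{eq:plateau} again,
$\log k-\sI(s_0)\ge\sI(s_1)-\sI(s_0)\ge N/(17\theta)$. Thus~\eqref{eq:ent} is at
least $N/(18\theta)\ge\sqrt N/(54c)\ge18\sqrt N/p$.
\end{proof}

For the global algorithm we use the following theorem of Lelarge and Miolane. For
a positive semidefinite matrix $\mathbf S$, write
$\sI(\mathbf S)=I(\xi;\mathbf S^{1/2}\xi+Z)$.

\begin{proposition}[{\cite[Section 2.8]{LM}}]\label{prop:LM}
Let $\xi^{(1)},\dots,\xi^{(n)}$ be independent copies of a vector
$\xi\in\mathbb R^N$ with $\E\,\xi\xi^{\mathsf T}=\Id$. For $u<v$ let
$\mathbf Y_{uv}=\sqrt{\theta/n}\;\xi^{(u)}\cdot\xi^{(v)}+Z_{uv}$, with independent
standard Gaussians $Z_{uv}$. Then
\[
\lim_{n\to\infty}\frac1nI(\xi^{(1)},\dots,\xi^{(n)};\mathbf Y)
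=\inf_{\mathbf S\succeq0}\Big\{\sI(\mathbf S)+\frac{\|\theta\,\Id-\mathbf S\|_F^2}{4\theta}\Big\}.
\]
\end{proposition}

We take $\xi^{(v)}=\xi(\sigma_v)$. The next lemma is a version of the Gaussian
comparison in~\cite{DAM,LM}, and is proved in Appendix~\ref{app:gauss}.

\begin{lemma}\label{lem:gauss}
With the code and $\theta$ fixed,
$\limsup_n\frac1n|I(\sigma;G)-I(\sigma;\mathbf Y)|=O(\lambda)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The bound for $G_t(v)$ follows from Proposition~\ref{prop:local} and local
convergence.

For the other bound, we first show that the infimum in Proposition~\ref{prop:LM}
is at least $\sI(s_1)$. Let $\mathbf S$ have eigenvalues $a_1,\dots,a_N$, and
obtain $\mathbf S'$ by replacing each $a_i$ with $a_i\wedge s_1$. An observation
of strength $s_1\Id$ is equivalent to two independent observations of strengths
$\mathbf S'$ and $s_1\Id-\mathbf S'$. After the first, the best linear estimator
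has error covariance $(\Id+\mathbf S')^{-1}$. The Gaussian maximum entropy bound,
applied to the second, gives
\[
\sI(s_1)-\sI(\mathbf S)\le\sI(s_1)-\sI(\mathbf S')\le\frac12\sum_i\log\frac{1+s_1}{1+a_i\wedge s_1}.
\]
It is thus enough to check that
\[
\psi(a)=\frac12\log\frac{1+a\wedge s_1}{1+s_1}+\frac{(\theta-a)^2}{4\theta}\ge0
\qquad\text{for all }a\ge0.
\]
This is clear for $a\ge s_1$. On $[0,s_1]$ we have
$\psi'(a)=\frac{a(a+1-\theta)}{2\theta(1+a)}$, so the minimum there is
$\psi(\theta-1)=\frac1{4\theta}-\frac12\log(1+\frac1{4\theta})>0$.

By Lemmas~\ref{lem:code} and~\ref{lem:gauss}, for small $\lambda$,
\[
\limsup_n\tfrac1nH(\sigma\mid G)\le\log k-\sI(s_1)+O(\lambda)\le7\sqrt N .
\]
By exchangeability, the terms in the chain rule for $H(\sigma\mid G)$ are
nonincreasing. So the entropy of $\sigma_v$ given $G$ and $i$ other labels is at
most $H(\sigma\mid G)/(i+1)$. Averaging over $i\sim\mathrm{Binomial}(n-1,p)$ gives
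$H(\sigma_v\mid G,\omega)\le H(\sigma\mid G)/(pn)$, which completes the proof.
\end{proof}

\begin{remark}
On the tree, the constant need not depend on $p$. Take the model built with
$c=10^{-5}$, and any $p\le\frac1{100}$. Lemma~\ref{lem:code} gives
$\int_{s_1}^\infty\mmse\le12/\sqrt N$, so $\theta\mmse(s_1+\frac12)\le72c$. The
recursion~\eqref{eq:SE} also holds for $\mu_t^+$, started from $\alpha_0=1$, and
then keeps $\theta\alpha_t\ge s_1+\frac12$. For $\mu_t^-$ it keeps
$\theta\alpha_t\le s_0$. Hence the boundary stays relevant as $p\to0$.
\end{remark}

\section{Optimal recovery in the many clusters regime}

\begin{theorem}\label{thm:many}
There are absolute constants $c_0,C_0>0$ with the following property. Let $K$ be
invertible and let $Q$ be informative. Suppose that either
\begin{enumerate}
\item[(a)] $\pi_*\le c_0/B^2$ and $d\lambda^2\ge1$, or
\item[(b)] $d\lambda^2\ge C_0B\log(2B)$.
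\end{enumerate}
Then the boundary is irrelevant and local information suffices.
\end{theorem}

Now $V$ contains the indicator $\one_i$ of every cluster. An indicator equals its
own square, so it has a quadratic unbiased estimator as well as a linear one. For
small clusters, mixing the two improves on Lemma~\ref{lem:linear} enough to lift
$m_t$ to a constant, even when $\theta=1$. This is an asymmetric counterpart of
the second-order gain found by Sly~\cite{Sly} for the Potts model. Once $m_t$ is
constant, labels are identified with very small error, and a Bhattacharyya bound
gives contraction, as in~\cite{ACGP,GP}.

\begin{lemma}\label{lem:jump}
If $K$ is invertible, $\theta\ge1$ and $\pi_*\le1/(32B^2)$, then $m_t>\frac14$ for
all large $t$.
\end{lemma}

\begin{proof}
Suppose that $m=m_t\le\frac14$, and take $\nu=\mu_t^-$. Write $c_i=c_{\one_i}$ and
$W_i=W_{\one_i}$, and let $U_i=d^{-2}\sum_{j\ne j'}c_i(z_j)c_i(z_{j'})$. Put
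$b=4m$. For a function $h$, consider the estimator
$W=(1-b)W_h+b\sum_ih(i)U_i$. Given $X=x$,
\[
W-h(x)=\Big[(1-b)\big(W_h-h(x)\big)+2b\,h(x)(W_x-1)\Big]
+\frac b{d^2}\sum_ih(i)\,\mathcal I_2(c_i\otimes c_i).
\]
The two parts are centered and uncorrelated. By Lemma~\ref{lem:linear},
$\Var(W_x\mid X=x)\le B\pi_*/m$. So the $\pi$-averaged variance of the bracket is
at most
\[
\big(1-b+2b\sqrt{B\pi_*}\big)^2\,\frac{\|h\|^2}m\le\frac{(1-2m)^2}m\|h\|^2
\le\Big(\frac1m-3\Big)\|h\|^2 .
\]
Let $\Sigma$ be the covariance matrix of $(W_i)_i$ given $X=x$. By
Lemma~\ref{lem:linear}, $0\preceq\Sigma\preceq\Sigma'=\frac Bm\operatorname{diag}(\pi)$.
The Schur product theorem gives $\Sigma\circ\Sigma\preceq\Sigma'\circ\Sigma'$ for
the entrywise squares. The second part therefore has variance
\[
2b^2\sum_{i,i'}h(i)h(i')\Sigma_{ii'}^2\le\frac{2b^2B^2\pi_*}{m^2}\|h\|^2\le\|h\|^2 .
\]
Lemma~\ref{lem:linear}, with $a=1/m-2$, gives $1/m_{t+1}\le1/m_t-1$. This can
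happen only finitely many times.
\end{proof}

\begin{proposition}\label{prop:bhatt}
If $K$ is invertible and $\nu$ is $m$-informative, then
\[
\Gamma(\nu,g,w)\le\frac{3B^4}m\,\|w\|^2\,\max_i\frac1{\pi(i)}\exp\Big(-\frac{\theta m}{8B\pi(i)}\Big).
\]
\end{proposition}

\begin{proof}
For $i\ne j$ let $R_{ij}=d\,\|K(i,\cdot)-K(j,\cdot)\|^2$. Since
$K(i,\cdot)=K\one_i/\pi(i)$, we have $R_{ij}\ge\theta(1/\pi(i)+1/\pi(j))$. Let
$X,X'$ be independent posterior samples. Writing the covariance in terms of their
difference and using Jensen's inequality,
\[
\Gamma\le\frac14\sum_{i\ne j}\Pr[X=i,X'=j]\,R_{ij}\,\big(u(i)-u(j)\big)^2 .
\]
The Bhattacharyya coefficient between the laws of $Y$ given $i$ and given $j$ is
at most
\[
\exp\Big(-\frac d2\int\big(\sqrt{f_z(i)}-\sqrt{f_z(j)}\big)^2\nu(dz)\Big)\le e^{-mR_{ij}/(8B)}.
\]
The posterior probabilities $q_i,q_j$ satisfy $q_iq_j\le\frac12\sqrt{q_iq_j}$, and
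the law of $X$ is at most $B\pi$. Hence
\[
\Pr[X=i,X'=j]\le\frac B2\sqrt{\pi(i)\pi(j)}\;e^{-mR_{ij}/(8B)} .
\]
Now use $Re^{-mR/(16B)}\le6B/m$ and $(u(i)-u(j))^2\le2B^2(w(i)^2+w(j)^2)$. With
$\tau=\theta m/(16B)$ we get
\[
\Gamma\le\frac{3B^4}m\Big(\sum_iw(i)^2\sqrt{\pi(i)}\,e^{-\tau/\pi(i)}\Big)
\Big(\sum_j\sqrt{\pi(j)}\,e^{-\tau/\pi(j)}\Big).
\]
Factoring $\max_i\pi(i)^{-1/2}e^{-\tau/\pi(i)}$ out of each sum gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
We check the hypothesis of Lemma~\ref{lem:step}, with $\gamma$ given by
Proposition~\ref{prop:bhatt}.

In case (a), take $c_0\le1/32$, so that Lemma~\ref{lem:jump} allows $m=\frac14$.
Each $y=1/\pi(i)$ satisfies $y\ge B^2/c_0$, and in particular $B\le\sqrt y$. Thus
\[
B\gamma\le\sup_{y\ge1/c_0}12\,y^{7/2}e^{-\sqrt y/32},
\]
which is less than $1$ for small $c_0$.

In case (b), Lemma~\ref{lem:linear} allows $m=\frac12$ when $C_0$ is large. Thus
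\[
B\gamma\le\sup_{y\ge1}6B^5y\,(2B)^{-C_0y/16},
\]
which is less than $1$ for large $C_0$. In both cases Lemma~\ref{lem:tree}
finishes the proof.
\end{proof}

\appendix

\section{Two Standard Comparisons}

\subsection{Proof of Lemma~\ref{lem:tree}}\label{app:tree}

Fix $t\ge1$, and let $U$ be the set of nodes at distance less than $t$ from $v$.
Given $G$, $\omega$ and all labels outside $U$, the posterior of $\sigma_U$ is
proportional to
\[
\prod_{u\in U}\pi(\sigma_u)Q(\omega_u\mid\sigma_u)
\prod_{\substack{\text{edges }uu'\\\text{meeting }U}}K(\sigma_u,\sigma_{u'})
\prod_{\substack{\text{non-edges }uu'\\\text{meeting }U}}\Big(1-\frac{dK(\sigma_u,\sigma_{u'})}n\Big).
\]
The size of $G_t(v)$ is tight, and the label frequencies converge to $\pi$. So
with high probability the last product is
$(1+o(1))\prod_{u\in U}e^{-d(K1)(\sigma_u)}$, uniformly in $\sigma_U$. The
resulting posterior density $\ell^*$ of $\sigma_v$ is then within $o(1)$ of
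$\ell_t^+$ computed on the tree $G_t(v)$.

Let $\ell^{\mathrm{BP}}$ be the density of $\mathrm{BP}_t(v)$. It is a function of
$(G,\omega)$, and equals $\ell_t^-$ computed on the same tree. The posterior
density of $\sigma_v$ given $(G,\omega)$ is $\E[\ell^*\mid G,\omega]$. By Jensen's
inequality and local convergence,
\[
\E\big\|\E[\ell^*\mid G,\omega]-\ell^{\mathrm{BP}}\big\|^2\le\E\|\ell^*-\ell^{\mathrm{BP}}\|^2
=\E\|\ell_t^+-\ell_t^-\|^2+o(1).
\]
This norm dominates the total variation distance. Let $n\to\infty$ and then
$t\to\infty$. \qed

\subsection{Proof of Lemma~\ref{lem:gauss}}\label{app:gauss}

Put $\kappa_{uv}=\xi(\sigma_u)\cdot\xi(\sigma_v)$ and
\[
\eta_{uv}=-\log\Big(1-\frac{dK(\sigma_u,\sigma_v)}n\Big)=\frac dn\big(1+\lambda\kappa_{uv}+O(1/n)\big).
\]
For $s\in[0,1]$, observe for each pair $u<v$ a $\mathrm{Poisson}(s\eta_{uv})$
count and the variable $\sqrt{(1-s)\theta/n}\,\kappa_{uv}+Z_{uv}$. Let $I_s$ be the
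mutual information between $\sigma$ and these observations, and let a bar denote
the posterior mean. The derivative formulas for Poisson and Gaussian
channels~\cite{GSV08,GSV05} give
\[
\frac{\partial I_s}{\partial s}=\sum_{u<v}\Big(\E\big[\eta_{uv}\log\eta_{uv}-\bar\eta_{uv}\log\bar\eta_{uv}\big]
-\frac\theta{2n}\,\E(\kappa_{uv}-\bar\kappa_{uv})^2\Big).
\]
Since $\kappa_{uv}$ is bounded, Taylor expansion shows that the first expectation
is
\[
\frac dn\Big(\frac{\lambda^2}2\,\E(\kappa_{uv}-\bar\kappa_{uv})^2+O(\lambda^3)+O(1/n)\Big).
\]
As $d\lambda^2=\theta$, the main terms cancel, and
$|I_1-I_0|\le O(\lambda n)+o(n)$.

Now $I_0=I(\sigma;\mathbf Y)$. At $s=1$, the pairs with a nonzero count form a
copy of $G$. This graph has $O(n)$ edges in expectation, and each has a count
larger than one with probability $O(1/n)$. So the counts have entropy $O(\log n)$
given $G$, and $I_1=I(\sigma;G)+O(\log n)$. \qed

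\end{document}
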